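\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypothesis}{Hypothesis (F)}
\numberwithin{equation}{section}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\x}{\underline{x}}
\newcommand{\y}{\underline{y}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
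\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{On the Hasse Principle for Zero-Cycles on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the finiteness of Tate--Shafarevich groups, we show that zero-cycles of degree one obey the Hasse principle on every smooth complete intersection in $\PP^{n-1}_\Q$ of type $(d_1,\dots,d_R)$ with $n\geq 9(d_1+\dots+d_R)^2$. The circle method needs exponentially many variables in the degrees. Our proof uses rational curves on spaces of maps to produce a surface of Kummer type, on which we carry out a descent.
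\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\PP^{n-1}_\Q$ be a smooth complete intersection, cut out by forms $F_1,\dots,F_R$ of degrees $d_1,\dots,d_R\geq 2$, and put
\[D:=d_1+\dots+d_R.\]
A conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts that $X$ satisfies the Hasse principle once $n>D$ and $\dim X\geq 3$. The known results are exponentially far from this. When all the degrees equal $d$, Birch \cite{Birch} needs a number of variables of order $R^2d2^d$, and Browning and Heath-Brown \cite{BHB} extended his theorem to differing degrees. For quadrics and cubics, Rydin Myerson \cite{RM1}, \cite{RM2} made the dependence on $R$ linear. For two cubics, Northey and Vishe \cite{NV} lowered Birch's $49$ variables to $39$. For one form, Diao and Wurzinger \cite{DW} recently reached $n\geq 2^{d+1}-3$. The factor $2^d$ is the price of repeated differencing. Over $\FF_q(t)$, with large $q$ and characteristic greater than $d$, Hase-Liu \cite{HL} has shown that quadratically many variables suffice for one form, but no analogue of his argument is known over $\Q$.

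In this paper we obtain a quadratic bound over $\Q$ for the companion problem on zero-cycles. A variety has a zero-cycle of degree one when the degrees of its closed points have no common factor. The local-global principle for such cycles is the subject of conjectures of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (see \cite{CT95}). Saito \cite{Saito} treated curves whose Jacobian has finite Tate--Shafarevich group, and Harpaz and Wittenberg \cite{HW} treated a wide class of fibrations. An arbitrary complete intersection offers no suitable fibration, and we know of no earlier result for all smooth $X$ of large degree, conditional or not, that goes beyond the range of the circle method.

For a prime $\ell$ and a binary form $h$ of degree divisible by $\ell$, let $C_h$ be the cyclic cover $z^\ell=h(s_0,s_1)$ of $\PP^1$. We use the following case of the standard finiteness conjecture.

\begin{hypothesis}
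For every prime $\ell$, number field $k$ and separable $h$ over $k$, the $\ell$-primary part of the Tate--Shafarevich group of the Jacobian of $C_h$ is finite.
\end{hypothesis}

\begin{theorem}\label{thm:main}
Assume Hypothesis (F). Let $X\subset \PP^{n-1}_\Q$ be a smooth complete intersection of type $(d_1,\dots,d_R)$ with
\[n\geq 9(d_1+\dots+d_R)^2.\]
If $X$ has a zero-cycle of degree one over every completion of $\Q$, then it has one over $\Q$.
\end{theorem}

No genericity is asked of $X$, and the degrees are arbitrary. For hypersurfaces the range is, up to the factor $9$, the range $n>d^2$ of Artin's conjecture, and it is wider than that of \cite{DW} for all $d\geq 9$. The theorem falls short of the full Hasse principle in two ways: it is conditional, and it produces zero-cycles rather than rational points. It also gives nothing new in small degree, such as for two cubics.

The geometric half of the proof is unconditional. To state it, fix a prime $\ell$ and a primitive $\ell$-th root of unity $\zeta$. An \emph{$\ell'$-extension} of a field is a finite extension of degree prime to $\ell$, and an \emph{$\ell'$-point} is a point over such an extension. Let $k$ be a number field containing $\zeta+\zeta^{-1}$. We call a pair of separable binary forms $f,g$ over $k$ \emph{admissible} if the following hold.
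\begin{enumerate}
\item[(A1)] Their degrees $N,N'\geq 8$ are divisible by $\ell$, and the Galois group of $fg$ over $k(\zeta)$ is $S_N\times S_{N'}$.
\item[(A2)] Both $C_f$ and $C_g$ have $\ell'$-points over every completion of $k$.
\item[(A3)] If $\ell$ is odd, then $\zeta\notin k$ and $N,N'$ are odd. If $\ell=2$, there are odd places $w,w'$ at which $f,g$ are integral and $(\disc f,\disc g)$ has valuations $(1,0)$ and $(0,1)$ respectively.
\end{enumerate}

\begin{theorem}\label{thm:geom}
Let $n\geq 9D^2$. Suppose that $X$ has an $\ell'$-point over every completion of $\Q$, but not over $\Q$. Then there are a number field $k$ over which $X$ has no $\ell'$-point, an admissible pair $f,g$ over $k$, and a rational map
\[C_f\times C_g\dashrightarrow X_k\]
which is invariant under the diagonal action of $\mu_\ell$.
\end{theorem}

Let us outline the argument. By Sylow theory, it is enough to descend a point of $X$ through one cyclic extension $L/k$ of degree $\ell$. We view such a point as one fibre of a cyclic cover, and use the rational connectedness of $X$ to grow it into a map $C_f\to X$. The local points of $X$ allow us to make $C_f$ everywhere locally soluble. This does not suffice, because curves fail the Hasse principle. We therefore repeat the construction with $X$ replaced by the space $\cM_f$ of maps $C_f\to X$. This space is rationally connected when $n\geq 9D^2$, which is where the quadratic bound comes from. The result is a $\mu_\ell$-equivariant map from a second curve $C_g$ to $\cM_f$.

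We may now twist. For every $B\in k^*$ the surface $C_{Bf}\times C_{Bg}$ maps rationally to $X$. We choose $B$ so that the Selmer groups of both Jacobians are as small as possible. Hypothesis (F) then forces both curves to carry a divisor of degree one.

This last step is the method which Swinnerton-Dyer \cite{SD} devised for diagonal cubic surfaces. We run it with the twisting technique of Mazur and Rubin \cite{MR}, and for $\ell=2$ our descent is close to that of Harpaz and Skorobogatov \cite{HS}. The smoothing of combs over large fields is due to Koll\'ar \cite{Ko99}, and equivariant rational curves were used by Tian and Zong \cite{TZ}. The idea that spaces of curves become rationally connected in the quadratic range comes from de Jong, He and Starr \cite{dJS}, \cite{dJHS}, who applied it over function fields of surfaces. Our dimension count in Section \ref{sec:maps} is in the spirit of \cite{HL}. The new ingredient is the passage from an arbitrary $X$ to a product of two curves over a number field.

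\section{Background on rational curves}\label{sec:back}

From now on $n\geq 9D^2$, the prime $\ell$ is fixed, and all fields have characteristic zero. Let $k^{(\ell)}$ be the fixed field of a Sylow pro-$\ell$ subgroup of $\Gal(\overline k/k)$. It contains $\zeta$, and its finite extensions have $\ell$-power degree. A $k$-variety has an $\ell'$-point if and only if it has a $k^{(\ell)}$-point.

A field $K$ is \emph{large} if every $K$-scheme of finite type with a $K((\ve))$-point has a $K$-point. On a smooth connected variety over such a field, the rational points are dense as soon as there is one. Local fields, algebraically closed fields and the fields $k^{(\ell)}$ are large (see \cite{Pop}, \cite{CT00}).

Our first lemma moves an $\ell'$-point while keeping control of it at finitely many places.

\begin{lemma}\label{lem:spec}
Let $V$ be a smooth geometrically integral quasi-projective variety of positive dimension over a number field $k$, and let $Q\in V$ be a closed point of degree prime to $\ell$. Suppose that we are given:
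\begin{enumerate}
\item[(i)] a connected finite \'etale cover $U'$ of a dense open set $U\subset V$;
\item[(ii)] a morphism $W\to V$ and a finite set $\Sigma$ of places such that, over each completion of $k(Q)$ above $\Sigma$, the fibre $W_Q$ has an $\ell'$-point at which $W\to V$ is smooth;
\item[(iii)] a point $P_v\in V(k_v)$ for each of finitely many places $v\notin\Sigma$.
\end{enumerate}
Then there is a closed point $P\in U$ of degree prime to $\ell$ with the following properties. The fibre $U'_P$ is connected. The fibre $W_P$ has an $\ell'$-point over each completion of $k(P)$ above $\Sigma$. For each $v$ in (iii), some embedding $k(P)\to k_v$ takes $P$ as close as we please to $P_v$.
\end{lemma}

\begin{proof}
By Bertini's theorem and weak approximation, an intersection of hypersurfaces of large degree through $Q$ gives a smooth geometrically integral curve which meets $U$, passes close to each $P_v$, and has connected preimage in $U'$. So we may assume that $V$ is a curve. Take a large $m$ prime to $\ell$, and a function $h$ on the smooth compactification of $V$ with polar divisor $mQ$. After moving $P_v$ slightly, $h$ is finite and \'etale there.

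By Hilbert's irreducibility theorem with approximation \cite{Ek}, there is $\lambda\in k$ which is very large at each place of $\Sigma$, is close to each $h(P_v)$, and is such that $P:=h^{-1}(\lambda)$ is a closed point of $U$ with $U'_P$ connected. Its degree is $m\deg Q$. The last property follows from the implicit function theorem.

Let $K$ be a completion of $k(P)$ above $v\in\Sigma$. Over $\overline{k}_v$ the point $P$ is close to a conjugate of $Q$. By Krasner's lemma (or trivially, if $v$ is infinite), $K$ contains the corresponding completion $K_0$ of $k(Q)$. The morphism $W\to V$ has an analytic section near $Q$, defined over an $\ell'$-extension $K_1$ of $K_0$. Hence $W_P$ has a point over $K\otimes_{K_0}K_1$, and this algebra has a factor of degree prime to $\ell$ over $K$.
\end{proof}

A morphism $\eta$ from $\PP^1$ to a smooth variety $Y$ is \emph{very free} if $\eta^*T_Y$ is ample. A smooth projective variety is rationally connected when it contains such a curve over the algebraic closure. This holds for $X$, which is Fano (see \cite{Ko96}). We quote two results.

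\begin{lemma}[Koll\'ar]\label{lem:kollar}
Let $Y$ be a smooth projective rationally connected variety over a field $k$. There is a geometrically integral $k$-variety $\cW$ of very free curves on $Y$ such that $\eta\mapsto(\eta(0),\eta(\infty))$ is a smooth morphism, with geometrically integral fibres, from $\cW$ onto a dense open subset of $Y\times Y$.
\end{lemma}

This is \cite[Theorem 3]{Ko03}, applied over $k(Y)$ to the generic point and then spread out.

\begin{lemma}[Koll\'ar--Szab\'o, Koll\'ar]\label{lem:ks}
For all but finitely many primes $p$, and every finite extension $K/\Q_p$, any two points of $X(K)$ are the images of $0$ and $\infty$ under a very free morphism defined over $K$.
\end{lemma}

Indeed, for large $p$ the reduction of $X$ is smooth and separably rationally connected, so $X(K)$ is a single $R$-equivalence class by \cite{KSz}. Over a large field, $R$-equivalent points lie on one very free curve by \cite{Ko04}.

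We now turn to the equations of $X$. Let $\widehat X\subset\AA^n\setminus\{0\}$ be the cone over $X$, and define a vector bundle $\hT$ on $X$ by
\begin{equation}\label{eq:That}
0\to\hT\to\cO_X(1)^n\xrightarrow{(\partial_jF_i)}\bigoplus_{i=1}^R\cO_X(d_i)\to0.
\end{equation}
It is an extension of $T_X$ by $\cO_X$. If $\xi$ is very free, then $\xi^*\hT$ is ample. To see this, note that by Euler's identity the subbundle $\cO$ lies in the image of the map $\cO(1)^2\to\xi^*\hT$ given by the two partial derivatives of $\xi$. Thus any homomorphism $\xi^*\hT\to\cO$ factors through $\xi^*T_X$, and so vanishes.

The cone in $\C^n$ on which $(\partial_jF_i)$ has rank less than $R$ meets $F_1=\dots=F_R=0$ only at the origin, so it has dimension at most $R$. We may therefore fix a subspace $V_0\subset\C^n$ with
\begin{equation}\label{eq:V0}
\dim V_0=n-R,\qquad \operatorname{rank}(\partial_jF_i(\underline v))=R\quad\text{for all }0\neq\underline v\in V_0.
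\end{equation}

Two standard facts will each be used twice. Firstly, the dimension of an affine variety is at most that of the cone cut out by the leading homogeneous parts of any polynomials vanishing on it. Secondly, suppose that a cone in $\AA^M$ is cut out by $m$ forms, whose differentials are independent on it outside a subset of dimension at most $M-m-2$. Then the cone is a complete intersection, normal by Serre's criterion, and connected. Hence it is integral.

Let $\Pi_{p,q}$ be the space of forms of bidegree $(p,q)$ in $(s_0,s_1;t_0,t_1)$. We call $\Phi\in\Pi_{p,q}^n$ \emph{spanning} if the $n$ vectors $(\partial_jF_i(\Phi))_{i\leq R}$ span $\bigoplus_i\Pi_{(d_i-1)p,(d_i-1)q}$. A spanning $\Phi$ has no base points.

\begin{lemma}\label{lem:span}
Let $(p,q)$ be $(1,0)$ or $(2,2)$. The spanning solutions of $F_1(\Phi)=\dots=F_R(\Phi)=0$ form a non-empty smooth geometrically integral variety over $\Q$.
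\end{lemma}

\begin{proof}
Let $\alpha=(\alpha_i)$ be a non-zero linear functional on the direct sum above, and let $Z_\alpha$ be the set of $\Phi$ with $\sum_i\alpha_i(\partial_jF_i(\Phi))=0$ for all $j$. Let $d$ be the largest $d_i$ with $\alpha_i\neq0$. Since $(d-1)$-th powers span, there is $u\in\Pi_{p,q}$ for which the numbers $\lambda_i=\alpha_i(u^{d-1})$, with $d_i=d$, are not all zero. At $\Phi=u\underline v$ the leading parts of our equations are $\sum_{d_i=d}\lambda_i\partial_jF_i(\underline v)$. By \eqref{eq:V0} these have no non-trivial common zero in $V_0$, so $Z_\alpha$ has codimension at least $n-R$.

Hence the non-spanning $\Phi$ have codimension at least
\[n-R+1-\sum_i(2d_i-1)^2\geq 2+\sum_i(2d_i+1)^2,\]
because $9D^2\geq 8\sum d_i^2+3R+1$. The solutions are cut out by at most $\sum(2d_i+1)^2$ forms, whose differentials are independent at any spanning $\Phi$. The lemma follows.
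\end{proof}

We write $\cB$ for this variety when $(p,q)=(2,2)$. When $(p,q)=(1,0)$ we speak of \emph{spanning lines}. By \eqref{eq:That}, $H^1(\hT(-1))=0$ on such a line.

A \emph{tree} is a proper geometrically connected nodal curve $T$ of arithmetic genus zero. A vector bundle on $T$ is \emph{nef} if on each geometric component it is a sum of line bundles of non-negative degree. A nef bundle is globally generated and has $H^1=0$. The vanishing of $H^1$ persists if, on one component, we only assume that $H^1=0$.

A line bundle $\cA$ on $T$ and a section $f$ of $\cA^\ell$ define a cyclic cover $\pi:C\to T$ with equation $z^\ell=f$, and $\pi_*\cO_C=\bigoplus_{0\leq i<\ell}\cA^{-i}$.

By a \emph{comb} over $K$ we mean a tree built from $\PP^1_K$, the handle, by successively attaching lines $\PP^1_E$ at smooth closed points with residue field $E$. It is the special fibre of the surface $\cT$ obtained from $\PP^1_{K[[\ve]]}$ by blowing up these points in turn. Line bundles on a comb lift to $\cT$, and so do sections of nef line bundles.

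\section{Initial setup}\label{sec:setup}

In this section we state four propositions and deduce our theorems from them.

Let $\cL$ be a line bundle on a projective curve $C$. We call a solution $\x\in H^0(C,\cL)^n$ of $F_1(\x)=\dots=F_R(\x)=0$ \emph{good} if it has no base points and the differential
\begin{equation}\label{eq:diff}
H^0(\cL)^n\to\bigoplus_iH^0(\cL^{d_i}),\qquad \y\mapsto(\y\cdot\nabla F_i(\x))_i,
\end{equation}
is surjective. If $H^1(\cL)=0$, then by \eqref{eq:That} this surjectivity is equivalent to $H^1(C,\x^*\hT)=0$.

Let $f$ be any binary form of degree $N=\ell a$, let $e\geq\ell a$, and put $\cL=\pi^*\cO(e)$ on $C_f$. Then $H^1(\cL)=0$, and
\begin{equation}\label{eq:H0}
H^0(C_f,\cL^j)=\bigoplus_{0\leq i<\ell}z^i\,\Pi_{je-ia,0}.
\end{equation}
The pairs $(f,\x)$ with $\x$ good form a $\Q$-variety $\cV_{a,e}$, which is smooth over the space $\AA^{N+1}$ of forms $f$. Let $\cM_f$ be its fibre over $f$, taken modulo scalars. The group $\mu_\ell$ acts on $\cM_f$ by $u\cdot\x=\x\circ u^{-1}$, and the evaluation map $C_f\times\cM_f\to X$ is invariant under the diagonal action.

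\begin{proposition}\label{prop:maps}
There is $c=c(n,D,\ell)\geq2\ell$ such that the following hold for every even $e\geq ca$.
\begin{enumerate}
\item[(i)] If $f$ is separable, then $\cM_f$ is geometrically integral. In particular, so is $\cV_{a,e}$.
\item[(ii)] For every $f$ and every $\Phi\in\cB$, the map
\[\xi_\Phi:(t_0:t_1)\mapsto\Phi(s_0^{e/2},s_1^{e/2};t_0,t_1)\]
is a very free curve in $\cM_f$, fixed pointwise by $\mu_\ell$.
\end{enumerate}
\end{proposition}

Suppose from now on that $X$ has an $\ell'$-point over every completion of $\Q$. It has a $\Q_p$-point for almost all $p$. By Krasner's lemma and weak approximation, there is thus an $\ell'$-extension $k_0$ of $\Q(\zeta+\zeta^{-1})$ over all of whose completions $X$ has a point. We make this extension totally ramified at an auxiliary prime not above $\ell$, so that $\zeta\notin k_0$ if $\ell$ is odd.

Fix a finite set $\Sigma_0$ of places of $k_0$, containing the infinite ones, with the following properties. For $v\notin\Sigma_0$, Lemma \ref{lem:ks} applies to all finite extensions of $k_{0,v}$, and both varieties of Lemma \ref{lem:span} have $k_{0,v}$-points. If $\ell$ is odd, then $\Sigma_0$ contains a place with $\zeta\notin k_{0,v}$.

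\begin{proposition}\label{prop:first}
Let $k$ be a finite extension of $k_0$, with $\zeta\notin k$ if $\ell$ is odd. Let $L/k$ be cyclic of degree $\ell$ and split at all places above $\Sigma_0$, and suppose that $X_L$ has an $\ell'$-point. Then there are an $\ell'$-extension $k'/k$, an integer $a\geq4$, an even $e\geq ca$, and $(f,\x)\in\cV_{a,e}(k')$ such that:
\begin{enumerate}
\item[(i)] $f$ is separable, with Galois group $S_{\ell a}$ over $k'(\zeta)$;
\item[(ii)] $C_f$ has an $\ell'$-point over every completion of $k'$;
\item[(iii)] if $\ell$ is odd, then $a$ is odd and $\zeta\notin k'$; if $\ell=2$, there is an odd place $w$, not above $\Sigma_0$, at which $f$ is integral and $\disc f$ has valuation $1$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:second}
Let $k'$ and $(f,\x)$ be as in Proposition \ref{prop:first}. Over some $\ell'$-extension of $k'$ there are a form $g$, such that $f,g$ is admissible, and a $\mu_\ell$-equivariant rational map $C_g\dashrightarrow\cM_f$.
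\end{proposition}

\begin{proposition}\label{prop:descent}
Assume Hypothesis (F), and let $f,g$ be admissible over $k$. Over some $\ell'$-extension of $k$ there is $B\neq0$ such that both $C_{Bf}$ and $C_{Bg}$ have a divisor of degree one.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
By a theorem of Moret-Bailly \cite{MB}, $X$ has a point over a finite Galois extension of $k_0$ in which every place of $\Sigma_0$ splits completely. This field does not contain $\zeta$ if $\ell$ is odd. A Sylow $\ell$-subgroup of its Galois group gives a tower $k_0\subset L_0\subset\dots\subset L_r$, in which $[L_0:\Q]$ is prime to $\ell$, each $L_{i+1}/L_i$ is cyclic of degree $\ell$, and $X(L_r)\neq\emptyset$. As $X$ has no $\ell'$-point over $L_0$, there is an $i$ such that it has one over $L_{i+1}$ but not over $L_i$. Apply Propositions \ref{prop:first} and \ref{prop:second} to $L_{i+1}/L_i$, and compose with the evaluation map.
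\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem fails, then for some $\ell$ there is no $\ell'$-point on $X$. Take $k,f,g$ from Theorem \ref{thm:geom}, and $B$ from Proposition \ref{prop:descent}. Twisting by the Kummer class of $B$ gives a rational map $C_{Bf}\times C_{Bg}\dashrightarrow X$. Its source is smooth and has a $k^{(\ell)}$-point. By the Lang--Nishimura lemma so does $X$, which is a contradiction.
\end{proof}

\section{Spaces of maps}\label{sec:maps}

Here we prove Proposition \ref{prop:maps}, working over $\C$. Let $C$ be a smooth connected projective curve of genus $\gamma$, and let $\cL$ have degree $b>2\gamma$. Put $W=\bigoplus_iH^0(\cL^{d_i-1})$. A linear functional $\alpha$ on $\bigoplus_iH^0(\cL^{d_i})$ defines a pairing $(y,w)\mapsto\alpha(yw)$ on $H^0(\cL)\times W$, whose rank we call $\rho(\alpha)$. Let
\[Z_\alpha:=\{\x\in H^0(\cL)^n:\alpha\text{ vanishes on the image of \eqref{eq:diff}}\}.\]

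\begin{lemma}\label{lem:rank}
If $\alpha\neq0$ and $Z_\alpha$ contains a solution $\x$ without base points, then $\rho(\alpha)\geq b-5\gamma$.
\end{lemma}

\begin{proof}
Otherwise the kernel of the pairing in $H^0(\cL)$ has dimension at least $4\gamma+2$. Its members vanishing at $2\gamma$ chosen points form a space of dimension at least $2\gamma+2$. The base divisor $E$ of this space satisfies $2\gamma\leq\deg E\leq b-2\gamma-1$. Two general members give exact sequences
\[0\to\cL^{d_i-2}(E)\to(\cL^{d_i-1})^{\oplus2}\to\cL^{d_i}(-E)\to0,\]
in which the first term has $H^1=0$. Hence $\alpha$ vanishes on $\bigoplus_iH^0(\cL^{d_i}(-E))$.

On the other hand, $H^0(\cL)$ surjects onto $\cL|_E$, and $(\partial_jF_i(\x))$ has rank $R$ at every point of $C$. So the image of \eqref{eq:diff} surjects onto $\bigoplus_i\cL^{d_i}|_E$. It follows that $\alpha=0$.
\end{proof}

\begin{lemma}\label{lem:codim}
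The codimension of $Z_\alpha$ in $H^0(\cL)^n$ is at least $(n-R)(\rho(\alpha)/D-\gamma)$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(\alpha)$. The set $Z_\alpha$ consists of those $\x$ for which the $n$ vectors $(\partial_jF_i(\x))_i\in W$ are killed by a certain $\rho$-dimensional space of functionals. Grade $W$ by the degrees $d_i$. The leading parts of these functionals form a graded space of dimension $\rho$. So for some degree $d$, taken by exactly $r\geq1$ of our forms, the corresponding graded piece has dimension at least $r(d-1)\rho/D$. Let $A\subset H^0(\cL^{d-1})^r$ be its annihilator. Then
\begin{equation}\label{eq:dimA}
\dim A\leq r\big((d-1)(b-\rho/D)+1\big),
\end{equation}
and $\dim Z_\alpha$ is at most the dimension of the cone
\[Z':=\{\x:(\partial_jF_i(\x))_{d_i=d}\in A\text{ for all }j\}.\]

Choose a general point $P\in C$, a local coordinate $t$, and a trivialisation of $\cL$ near $P$. Let $A_m\subset\C^r$ be the space of coefficients of $t^m$ in those members of $A$ which vanish to order at least $m$. We claim that $A_m\subset A_{m-1}$. As $P$ is general, any such member extends to a holomorphic family $(t-\tau)^mu(t,\tau)$ in $A$. Its derivative in $\tau$ at $\tau=0$ lies in $A$ and equals $-mu(0,0)t^{m-1}+O(t^m)$, which proves the claim. Since $\dim A=\sum_m\dim A_m$, the equality $A_m=\C^r$ forces $\dim A\geq r(m+1)$.

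Now let $\x\in H^0(\cL)\otimes V_0$ be a non-zero point of $Z'$, vanishing to order exactly $m$ at $P$. By \eqref{eq:V0}, applied to its leading coefficient, $A_{(d-1)m}=\C^r$. So $m\leq b-\rho/D$, by \eqref{eq:dimA}. Therefore $Z'$ meets the linear space $H^0(\cL(-m_0P))\otimes V_0$ only at the origin, where $m_0=\lfloor b-\rho/D\rfloor+1$. By Riemann--Roch this space has dimension at least $(n-R)(\rho/D-\gamma)$.
\end{proof}

\begin{lemma}\label{lem:irred}
There is $c_0=c_0(n,D)$ such that, for $b\geq c_0(\gamma+1)$, the good solutions in $H^0(\cL)^n$ form a non-empty irreducible variety.
\end{lemma}

\begin{proof}
The number of unknowns minus the number of equations is
\[\delta(b):=(n-D)b+(n-R)(1-\gamma).\]
It suffices to show that the solutions which are not good form a set of dimension at most $\delta(b)-2$.

We begin with those that have no base points. Since $(n-R)/D\geq8D$, Lemmas \ref{lem:rank} and \ref{lem:codim} show, on letting $\alpha$ vary, that they have dimension at most
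\[Db+nb-8Db+O_{n,D}(\gamma+1)\leq\delta(b)-2.\]
If $c_0$ is large, this holds for every line bundle of degree $b\geq c_0(\gamma+1)/2$.

A non-zero solution whose base divisor $E$ has degree $m\geq1$ comes from a solution without base points for $\cL(-E)$. If $m\leq b/2$, then by what we have just shown such solutions have dimension at most
\[m+\delta(b-m)\leq\delta(b)-(n-D-1)\leq\delta(b)-2.\]
If $m>b/2$, they have dimension at most $m+n(b-m+1)\leq(n+1)b/2+n$, which is again at most $\delta(b)-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maps}]
For separable $f$ the curve $C_f$ is smooth and connected, with $\gamma+1\leq\ell^2a$, and $\deg\cL=\ell e$. So (i) follows from Lemma \ref{lem:irred}, with $c=\ell\max\{c_0,2\}$.

For (ii), write $\x=\Phi(s_0^{e/2},s_1^{e/2};t_0,t_1)$, and consider the map
\[H^0(\cL)^n\to\bigoplus_iH^0(\cL^{d_i})\otimes\Pi_{0,2d_i-2},\qquad\y\mapsto(\y\cdot\nabla F_i(\x))_i.\]
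As $\Phi$ is spanning, the image contains every product of a section of $\cL$, a form of degree $2d_i-2$ in $s_0^{e/2},s_1^{e/2}$, and a member of $\Pi_{0,2d_i-2}$, placed in the $i$-th summand. All the degrees occurring in \eqref{eq:H0} for $j=1$ are at least $e/2$, so these products span and the map is surjective.

In particular, $\x$ is good for each value of $(t_0:t_1)$. Moreover, the vector bundle
\[\cN:=\ker\Big(H^0(\cL)^n\otimes\cO_{\PP^1}(2)\to\bigoplus_iH^0(\cL^{d_i})\otimes\cO_{\PP^1}(2d_i)\Big)\]
satisfies $H^1(\cN(-2))=0$, and so is ample. The bundle $\xi_\Phi^*T_{\cM_f}$ is a quotient of $\cN$. Finally, $\x$ does not involve $z$, so it is fixed by $\mu_\ell$.
\end{proof}

\section{The first curve}\label{sec:first}

In this section we prove Proposition \ref{prop:first}. A \emph{datum} consists of a tree $T$, line bundles $\cA$ and $\cE$ on $T$ with $\cA$ nef, a section $f$ of $\cA^\ell$, and a solution $\x\in H^0(C,\pi^*\cE)^n$ without base points on the associated cover $C$. Its \emph{degree} is $(\deg\cA,\deg\cE)$.

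Suppose that $T$ is a comb over $K$, and that
\begin{equation}\label{eq:unob}
H^1(T,\pi_*\x^*\hT)=0.
\end{equation}
Lift $\cA,\cE$ and $f$ to the surface $\cT$. The obstructions to lifting $\x$ lie in the group \eqref{eq:unob}, so $\x$ lifts too. If the degree $(a,e)$ satisfies $e\geq\ell a$, then by semicontinuity the generic fibre is a $K((\ve))$-point of $\cV_{a,e}$. We call it a \emph{smoothing} of the datum.

Let $b\in K^*$, let $K'=K[z]/(z^\ell-b)$, and let $\x_0\in\widehat X(K')$. The \emph{constant datum} $(b,\x_0)$ is the one on $\PP^1_K$ with trivial line bundles, $f=b$ and $\x=\x_0$. A \emph{tooth of weight $a_0$} at $(b,\x_0)$ is a datum on a chain of lines $\PP^1_K$ with the following properties:
\begin{itemize}
\item its fibre over the initial point of the chain is $(b,\x_0)$;
\item its degree is $(a_0,e_0)$, with $e_0\geq ca_0$ even, and $\pi_*\x^*\hT$ is nef;
\item its cover has a smooth $K$-point outside the initial fibre.
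\end{itemize}

\begin{lemma}\label{lem:tooth}
Let $K$ be algebraically closed, or a finite extension of $k_{0,v}$ with $v\notin\Sigma_0$. Then there are teeth of every weight $a_0\geq1$ at every $(b,\x_0)$.
\end{lemma}

\begin{proof}
We glue the point $(0,1)$ of each line to the point $(1,0)$ of the next, using the trivialisations which these coordinates give. On all lines but the last, we take $\cA$ trivial and $f=b$, so that the cover is $\PP^1_{K'}$.

Choose a spanning line $s_0\y+s_1\y'$ over $K$. By Lemma \ref{lem:ks}, or by rational connectedness, over each factor of $K'$ there is a very free curve joining the points $\x_0$ and $\y$ of $X$. After composing with power maps, these curves have the same degree. They define $\x$ on the first line, with $\x(1,0)=\x_0$ and $\x(0,1)=\lambda\y$ for some $\lambda\in K'^*$.

On the second line we put $\x=s_0\lambda\y+s_1\y'$. If the total degree of $\cE$ is now odd, we add a line with $\x=s_0\y'+s_1\y$. In either case we have arrived at a vector defined over $K$. Let $\xi$ be a very free curve over $K$ starting at this vector. On the last line, take $\cA=\cO(a_0)$, a separable $f$ with $f(1,0)=b$ and with a root in $\PP^1(K)$, and $\x=\xi(s_0^m,s_1^m)$ for an even $m\geq ca_0$.

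The bundle $\hT$ is nef on spanning lines and ample on very free curves. So $\pi_*\x^*\hT$ is nef on each line; on the last, its summands have degree at least $m-(\ell-1)a_0$. The root of $f$ gives the required $K$-point.
\end{proof}

\subsection{A curve which is soluble above $\Sigma_0$}

Let $k$ and $L$ be as in Proposition \ref{prop:first}, and put $\Omega=k^{(\ell)}$. Then $L\Omega=\Omega(\sqrt[\ell]{b})$ for some $b$, and there is a point $\x_0\in\widehat X(L\Omega)$. By Lemma \ref{lem:tooth} there is a tooth of weight $\ell^2$ at $(b,\x_0)$ over a finite extension $E$ of $\Omega$. Attach it to the constant datum at a closed point with residue field $E$. The resulting comb satisfies \eqref{eq:unob}. In its degree $(a_1,e_1)$, the integer $a_1\geq4$ is a power of $\ell$ and $e_1\geq ca_1$ is even.

A smoothing gives an $\Omega((\ve))$-point of $\cV_{a_1,e_1}$. By Hensel's lemma, its curve has a point over $L\Omega((\ve))$ with $z\neq0$. As $\Omega$ is large, there is an $\Omega$-point of $\cV_{a_1,e_1}$ whose curve has such a point over $L\Omega$. Let $Q$ be the corresponding closed point over $k$. Since $L/k$ splits above $\Sigma_0$, the curve attached to $Q$ has a smooth $\ell'$-point over each completion of $k(Q)$ above $\Sigma_0$.

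Apply Lemma \ref{lem:spec} to $V=\cV_{a_1,e_1}$. We take $U$ to be the locus where $f$ is separable, $U'=U_{k(\zeta)}$, and $W$ the universal curve. Replacing $k$ by $k(P)$, we still have $\zeta\notin k$ when $\ell$ is odd. We now have a point of $\cV_{a_1,e_1}(k)$ whose curve $C_1$ is smooth and has $\ell'$-points at all places above $\Sigma_0$.

\subsection{A pencil with a locally soluble fibre}

Let $\Sigma_1$ be the finite set of places at which $C_1$ has no $\ell'$-point. None of them lies above $\Sigma_0$. Choose a rational point of $\PP^1$ which is not a branch point, and let $(b,\x_0)$ now denote the fibre of our datum there.

For each $v\in\Sigma_1$, Lemma \ref{lem:tooth} gives a tooth of weight $2$ at $(b,\x_0)$ over $k_v$. Teeth with given degrees, together with the marked smooth point, are parametrised by a $k$-scheme of finite type. By Greenberg's approximation theorem \cite{Gr}, there is thus a tooth over a finite extension $E_v$ of $k$ contained in $k_v$.

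Take the datum of $C_1$ as a handle, attach the constant datum $(b,\x_0)$, and attach the teeth to the latter at distinct closed points with residue fields $E_v$. This comb satisfies \eqref{eq:unob}. Its degree $(a,e)$ has $a\geq a_1$ and $a\equiv a_1\pmod2$, and $e\geq ca$ is even. Its cover $C_2$ contains a dense open subset of $C_1$, and has a smooth $\ell'$-point over \emph{every} completion of $k$.

Let $(\hat f,\hat{\x})\in\cV_{a,e}(k((\ve)))$ be a smoothing. After rescaling $z$, the form $\hat f$ has coefficients in $k[[\ve]]$. Suppose that a form $f_\ve$ with coefficients in $k[\ve]$ is congruent to $\hat f$ modulo a sufficiently high power of $\ve$. Then it defines a cover of $\cT$ with the same special fibre $C_2$. As $\cV_{a,e}$ is smooth over $\AA^{N+1}$, it also lifts to a $k((\ve))$-point of $\cV_{a,e}$.

We can choose such an $f_\ve$ with three further properties:
\begin{enumerate}
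\item[(a)] $\disc f_\ve$ has a simple zero at $\ve=1$;
\item[(b)] $f_2$ is separable, with Galois group $S_N$ over $k(\zeta)$;
\item[(c)] the degree of $f_\ve$ in $\ve$ is divisible by $\ell$, and neither its leading coefficient nor any $f_\tau$ with $\tau\in\overline k^*$ is an $\ell$-th power in $\overline k[s_0,s_1]$.
\end{enumerate}
Indeed, (a) and (b) are obtained by interpolation. For (c), add $\ve^A(\ve-1)^2(\ve-2)h$, where $A+3$ is a large multiple of $\ell$ and $h$ is a general form. The $\ell$-th powers make up a cone of dimension $a+1$, so the forms $h$ to be avoided lie in a set of dimension at most $a+2<N+1$.

Let $\cC\to\PP^1_k$ be a smooth projective model of the pencil $C_{f_\ve}$. Each fibre is split, meaning that it has a geometrically irreducible component of multiplicity one. This property may be checked on any regular local model (see \cite{Sk}). It holds at $\ve=0$ because of $C_1$, and elsewhere by (c). By the Lang--Weil estimate and Hensel's lemma, there is a finite set $\Sigma$ of places such that
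\begin{equation}\label{eq:surj}
\cC(K)\to\PP^1(K)\text{ is surjective for all finite }K/k_v\text{ with }v\notin\Sigma.
\end{equation}
For every $v$, a smooth point of $C_2$ over an $\ell'$-extension $K$ of $k_v$ lifts to a $K((\ve))$-point of $C_{f_\ve}$. This specialises to a $K$-point of the fibre $\cC_0$, at which $\cC\to\PP^1$ is smooth.

\subsection{Proof of Proposition \ref{prop:first}}

The pull-back of $\cV_{a,e}$ along $\ve\mapsto f_\ve$ is smooth over the $\ve$-line, with geometrically integral generic fibre. Let $V\to\PP^1$ be a smooth projective compactification of it. Our $k((\ve))$-point specialises to a point $Q\in V(k)$ above $\ve=0$.

Apply Lemma \ref{lem:spec} with this $Q$, the set $\Sigma$, and $W=\cC\times_{\PP^1}V$. Let $U$ be the part of the pull-back on which $\ve\disc f_\ve\neq0$, shrunk so that the fibres of $W$ over it are the curves $C_{f_\ve}$. Let $U'$ be the cover of $U_{k(\zeta)}$ which orders the roots of $f_\ve$. It is connected by (b).

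When $\ell=2$ we also prescribe a local point. Take a place $v$ of large residue characteristic, with uniformiser $\varpi$, and put $\ve=1+\varpi$. By (a), $f_\ve$ is integral and its discriminant has valuation $1$. There is a $k_v$-point of $V$ above this $\ve$, by Proposition \ref{prop:maps}(ii) and because $\cB(k_v)\neq\emptyset$.

The point $P$ supplied by the lemma gives $k'=k(P)$ and $(f,\x)$ satisfying (i) and (iii). Property (ii) holds above $\Sigma$ by the lemma, and elsewhere by \eqref{eq:surj}. \qed

\section{The second curve}\label{sec:second}

We now prove Proposition \ref{prop:second}, writing $k$ in place of $k'$. Let $Y$ be a smooth projective $\mu_\ell$-equivariant compactification of $\cM_f$. It has a $k$-point, and it is rationally connected by Proposition \ref{prop:maps}. Let $\cW$ be the family given by Lemma \ref{lem:kollar}.

\subsection{Equivariant trees}

An \emph{equivariant tree of degree $m$} consists of the following:
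\begin{itemize}
\item a tree $T$, a nef line bundle $\cA$ of degree $m$, and a section $g$ of $\cA^\ell$, with associated cover $C$;
\item an equivariant morphism $\phi:C\to Y$ for which $\cN_\phi:=(\pi_*\phi^*T_Y)^{\mu_\ell}$ is nef;
\item a point $o\in C$ with $z\neq0$, lying above a smooth point of $T$.
\end{itemize}
The obstructions to deforming $g$ and $\phi$ along with $(T,\cA)$ lie in $H^1(\cA^\ell)=0$ and $H^1(\cN_\phi)=0$. So these objects form a smooth algebraic stack, in which those with smooth $T$ are dense.

Let $\cH_m$ be the scheme of those with $T=\PP^1$, $\cA=\cO(m)$ and $o=(s_0,s_1,z)=(1,0,1)$. Its points are pairs $(g,\phi)$, where $g$ lies in the space $\AA^{\ell m}$ of forms of degree $\ell m$ with $g(1,0)=1$. Since $\cN_\phi$ is nef, the morphism
\begin{equation}\label{eq:ev}
\cH_m\to\AA^{\ell m}\times Y,\qquad(g,\phi)\mapsto(g,\phi(o)),
\end{equation}
is smooth. Also, $\cH_m$ is a torsor over the above dense substack, under the connected group of automorphisms of a pointed line. Hence every equivariant tree over $\overline k$ determines one connected component of $\cH_{m,\overline k}$, namely the one containing its smoothings. This component does not change in a connected family.

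We will build equivariant trees from two kinds of piece. A very free or constant map $\eta:\PP^1\to Y$ gives a piece with trivial cover $\mu_\ell\times\PP^1$ and $\phi(u,t)=u\cdot\eta(t)$. Such pieces are always glued along the sheet $u=1$. When $\eta\in\cW$ we call the piece a \emph{stalk}.

Next, take any $g\in\AA^{\ell m}$, any $\Phi\in\cB$, and any morphism $p:\PP^1\to\PP^1$ of degree $\ell m$. Then $\phi=\xi_\Phi\circ p\circ\pi$ is equivariant. The bundle $\cN_\phi$ is a direct summand of $\bigoplus_{i<\ell}p^*\xi_\Phi^*T_Y\otimes\cO(-im)$, so it is nef. These pairs $(g,\phi)$ form a geometrically irreducible family over $k$, by Lemma \ref{lem:span}. They therefore lie in a single geometrically integral component $\cG_m$ of $\cH_m$. We call its members \emph{heads}, and attach them to other pieces at their marked points.

Consider two types of equivariant tree of degree $m$. Each has a constant line which carries $o$.
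\begin{enumerate}
\item[(I)] We attach to the constant line one head from $\cG_m$, and $m$ stalks, each at its point $\infty$.
\item[(II)] We attach to the constant line $m$ stalks, each at its point $0$. At the point $\infty$ of each stalk we attach a head from $\cG_1$.
\end{enumerate}
Type (II) will provide an $\ell'$-point, and type (I) will allow us to prescribe $g$.

\begin{lemma}\label{lem:merge}
All trees of types (I) and (II) determine the same component $V_m$ of $\cH_{m,\overline k}$, and this component is defined over $k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:kollar} and \eqref{eq:ev}, each type is parametrised by a non-empty geometrically irreducible $k$-variety. For type (I), the head ranges over a dense open subset of $\cG_m$. For type (II), the value of the constant line and the heads range over a dense open subset of $Y\times\cG_1^m$. In both cases the stalks then range over the geometrically integral fibres of a smooth morphism. It remains to connect one tree of each type.

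Fix a stalk $\eta$, and a head $G\in\cG_1$ which can be attached at $q=\eta(\infty)$. Start from the tree of type (II) made of $m$ copies of this pair. Slide the constant line along the stalks: give it the value $\eta(t)$, attach it to each stalk at the point $t$, and let $t$ move from $0$ to $\infty$. When $t=\infty$, two special points collide on each stalk, and a constant component appears between them. So the limit is a constant subtree with value $q$, carrying $o$, the $m$ stalks and the $m$ heads.

The space $\overline M_{0,2m+1}$ is connected. We may thus deform this subtree into two lines, one carrying $o$ and the stalks, and the other carrying the heads. The second line, with its heads, is the pull-back of $G$ under a map of degree $m$ from a pointed tree to $\PP^1$. Deform this map to one with smooth source, keeping the image of the marked point fixed. Pull-back preserves nefness, so we remain among equivariant trees.

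Finally, the pull-back of $G$ under a pointed morphism $\PP^1\to\PP^1$ of degree $m$ lies in $\cG_m$. One sees this by moving $G$ within $\cG_1$ to a head of the form $\xi_\Phi\circ p\circ\pi$. So we have reached a tree of type (I).
\end{proof}

\begin{lemma}\label{lem:points}
There are an integer $m_0\geq1$ and a power $m_1$ of $\ell$ with the following properties.
\begin{enumerate}
\item[(i)] If $m_1\mid m$, then $V_m$ has an $\ell'$-point.
\item[(ii)] The map $V_m(K)\to\AA^{\ell m}(K)$ is surjective for $K=\overline k$. If $m_0\mid m$, it is also surjective for $K=k_v$, whenever $v$ is not above $\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points of $Y$ over $\Omega=k^{(\ell)}$ are dense. For a general one $y$, the $\Omega$-variety of pairs consisting of a stalk starting at $y$ and a head from $\cG_1$ attached to it is non-empty. Let $m_1$ be the degree of one of its closed points. Attaching $m/m_1$ copies of this pair to a constant line gives a comb of type (II) over $\Omega$. Its smoothing is an $\Omega((\ve))$-point of $V_m$. As $\Omega$ is large, (i) follows.

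Choose a subvariety of $\cW$ which, under $\eta\mapsto\eta(\infty)$, is finite \'etale over a dense open set $Y_0\subset Y$. Let $m_0$ be its degree. Let $K$ be as in (ii), and let $g\in\AA^{\ell m}(K)$. Since $\cB(K)\neq\emptyset$, the fibre of $\cG_m$ over $g$ has a $K$-point. By \eqref{eq:ev} and the largeness of $K$, it has one with $\phi(o)\in Y_0$.

There is then an \'etale $K$-scheme of degree $m$ mapping to the variety of stalks which end at $\phi(o)$. So we obtain a comb of type (I) over $K$, with the head as its handle. Pull back $\cO(m)$ and $g$ from $\PP^1_{K[[\ve]]}$ to the surface $\cT$, and lift $\phi$. This gives a $K((\ve))$-point of the fibre of $V_m$ over $g$, and hence a $K$-point.
\end{proof}

\subsection{Proof of Proposition \ref{prop:second}}

Take $m=\ell^2m_1$ if $\ell$ is odd, and $m=4m_0m_1$ if $\ell=2$. Put $N'=\ell m$. The smooth morphism $V_m\to\AA^{N'}$ has $s_0^{N'}$ in its image, so over $\C$ it has a local analytic section there. In any neighbourhood of $s_0^{N'}$, the monodromy group of the roots is $S_{N'}$. Hence the cover of $V_m$ which orders the roots of $g$ is geometrically irreducible.

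Let $U\subset V_m$ be the dense open set where $g$ is separable and $\phi(o)\in\cM_f$. Let $U'$ be the above cover of $U$, with scalars extended to the splitting field of $f$ over $k(\zeta)$. It is connected.

When $\ell=2$, take the place $w$ of Proposition \ref{prop:first}. Take also an odd place $w'$, not above $\Sigma_0$, at which $f$ is integral with unit discriminant. By Lemma \ref{lem:points}(ii), there are points of $V_m$ over $k_w$ and $k_{w'}$ at which $g$ is integral and $\disc g$ has valuation $0$ and $1$ respectively.

Apply Lemma \ref{lem:spec} to these data, with $\Sigma=\emptyset$ and the $\ell'$-point of Lemma \ref{lem:points}(i). We obtain $(g,\phi)$ over an $\ell'$-extension of $k$, and (A1) and (A3) hold. Condition (A2) holds for $C_f$ by Proposition \ref{prop:first}, and for $C_g$ because of the rational point $o$. \qed

\section{Descent: Initial Consideration}\label{sec:sel}

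Let $f,g$ be admissible over $k$, and let $h$ denote either form. We say that a finite place $v\nmid\ell$ is \emph{good} if $f$ and $g$ are integral at $v$ with unit discriminants.

Let $\Theta$ be the set of roots of $h$. Summing coordinates defines a map $\deg:\FF_\ell^\Theta/\FF_\ell\to\FF_\ell$. Let $\Lambda=\Lambda_h$ be its kernel, and let $c_h\in H^1(k,\Lambda)$ be the class of the torsor $\deg^{-1}(1)$. The module $\Lambda$ is a simple representation of the symmetric group. The dot product identifies $\Lambda^*:=\Hom(\Lambda,\mu_\ell)$ with $\Lambda\otimes\mu_\ell$. If a permutation $\sigma$ fixes a root $\theta$, then as $\sigma$-modules
\begin{equation}\label{eq:perm}
\Lambda\oplus\FF_\ell\cong\FF_\ell^{\Theta\setminus\{\theta\}}.
\end{equation}

For $B\in k^*$, let $J$ be the Jacobian of $C_{Bh}$. The ramification points $P_\theta$ satisfy $\ell P_\theta\sim\pi^*\cO(1)$ and $\sum P_\theta\sim\pi^*\cO(\#\Theta/\ell)$. Modulo $\pi^*\cO(1)$, their linear combinations identify $\Lambda$ with $J[1-\zeta]$ (see \cite{PSch}). They also map $\deg^{-1}(1)$ equivariantly into $\Pic^1(C_{Bh})$. Thus $c_h$ maps to the class of $\Pic^1(C_{Bh})$ in $H^1(k,J)$.

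Let $\psi:J\to J/\Lambda$ be the quotient map, and put
\[L_v(B):=\ker\big(H^1(k_v,\Lambda)\to H^1(k_v,J)\big).\]
These local conditions define the Selmer group $S_h(B)\subset H^1(k,\Lambda)$ of $\psi$. Their annihilators define the Selmer group $S_h^*(B)\subset H^1(k,\Lambda^*)$ of the dual isogeny. When $\ell=2$, the Weil pairing identifies the two groups.

\begin{lemma}\label{lem:local}
Let $v$ be good. If $\ell\mid v(B)$, then $L_v(B)=H^1_{\mathrm{ur}}(k_v,\Lambda)$. Otherwise
\[H^1(k_v,\Lambda)=H^1_{\mathrm{ur}}(k_v,\Lambda)\oplus L_v(B).\]
When $\ell=2$, the first assertion also holds at the places $w,w'$ of (A3).
\end{lemma}

\begin{proof}
In the situation of the first assertion we may take $B$ to be a unit. Then $z^\ell=Bh$ is a regular model with geometrically integral special fibre. So $J$ has good reduction, or else $\ell=2$ and its N\'eron model has connected special fibre. In both cases it is standard that $L_v(B)$ is the unramified subgroup (see \cite[Section 4]{HS}).

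If $\ell\nmid v(B)$, then inertia acts on $J[\ell^\infty]$ through $\mu_\ell$, with invariants $\Lambda$. By inflation, $H^1_{\mathrm{ur}}(k_v,\Lambda)$ injects into $H^1(k_v,J[\ell^\infty])$. This group injects into $H^1(k_v,J)$, since $J(k_v)\otimes\Q_\ell/\Z_\ell=0$. Hence $L_v(B)$ meets the unramified subgroup trivially. Over the unramified extension $k_v(\zeta)$ the dual isogeny is $1-\zeta^{-1}$, so the same argument applies to it. Taking annihilators, we see that the two subgroups span $H^1(k_v,\Lambda)$.
\end{proof}

We call $B$ \emph{soluble} if $C_{Bf}$ and $C_{Bg}$ have $\ell'$-points over every completion of $k$ and, when $\ell=2$, the valuations of $B$ at $w$ and $w'$ are even. Thus $1$ is soluble. Our curves have divisors of degree $\ell$, so for soluble $B$ they have local divisors of degree one, and $c_h\in S_h(B)$.

Let $E$ be the splitting field of $fg$ over $k(\zeta)$, so that
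\[\Gal(E/k)=\Gal(k(\zeta)/k)\times S_N\times S_{N'}.\]
We consider the modules $\Lambda_f,\Lambda_g$ and, if $\ell$ is odd, also $\Lambda_f^*,\Lambda_g^*$. They are simple and pairwise non-isomorphic. We call a cohomology class \emph{movable} if it lies in $H^1(k,\Lambda_h)\setminus\FF_\ell c_h$, or if $\ell$ is odd and it is a non-zero element of $H^1(k,\Lambda_h^*)$.

\begin{lemma}\label{lem:prime}
Let $B$ be soluble, and let $\sigma\in\Gal(E/k)$ fix a root of $f$ and a root of $g$. Let $\kappa_i$ be movable classes with values in distinct modules $M_i$ from the above list, where $M_i^\sigma\neq0$. Then there are a good place $q$ and a soluble $B'$ such that:
\begin{enumerate}
\item[(i)] the Frobenius element at $q$ is conjugate to $\sigma$, each $\kappa_i$ is non-zero at $q$, and $c_f,c_g$ vanish at $q$;
\item[(ii)] if $S_h^*(B)\to H^1_{\mathrm{ur}}(k_q,\Lambda_h^*)$ is surjective, then $S_h(B')$ is the kernel of localisation at $q$ on $S_h(B)$;
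\item[(iii)] statement (ii) also holds with the roles of $\Lambda_h$ and $\Lambda_h^*$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of the places which are not good, other than $w$ and $w'$ when $\ell=2$, together with those at which $\ell\nmid v(B)$. Let $H$ be the maximal abelian extension of $k$ of exponent $\ell$ unramified outside $\Sigma$. We have $H\cap E=k$. For odd $\ell$ this is because the abelianisation of $\Gal(E/k)$ is a $2$-group. For $\ell=2$ it is because each of the three quadratic subfields of $E$ ramifies at $w$ or $w'$.

By Nakaoka's theorem \cite{Na}, restriction $H^i(S_N,\FF_\ell)\to H^i(S_{N-1},\FF_\ell)$ is bijective for $i\leq2$. By Shapiro's lemma, the $S_N$-module $\FF_\ell^N/\FF_\ell$ therefore has $H^0=H^1=0$. Hence $H^1(S_N,\Lambda_f)=\FF_\ell c_f$, and similarly for $g$. The other direct factors of $\Gal(EH/k)$ act trivially on $\Lambda_h$, which has no invariants, so $H^1(\Gal(EH/k),\Lambda_h)=\FF_\ell c_h$. For odd $\ell$ we have $H^1(\Gal(EH/k),\Lambda_h^*)=0$, since a central element acts by $-1$.

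It follows that each $\kappa_i$ restricts to a non-zero equivariant homomorphism on $\Gal(\overline k/EH)$. As the $M_i$ are simple and non-isomorphic, these homomorphisms together map onto $\bigoplus M_i$. So there is $\tau\in\Gal(\overline k/k)$ which induces $\sigma$ on $E$, is trivial on $H$, and satisfies $\kappa_i(\tau)\notin(\sigma-1)M_i$ for each $i$. Chebotarev's theorem gives a good place $q\notin\Sigma$ which splits in $H$ and satisfies (i). Here $c_h$ vanishes at $q$ because $h$ has a root over $k_q$.

By class field theory, the splitting of $q$ in $H$ gives $\beta\in k^*$ which is an $\ell$-th power at each place of $\Sigma$, has valuation $1$ modulo $\ell$ at $q$, and has valuation divisible by $\ell$ elsewhere. Put $B'=B\beta$. At the places of $\Sigma$ our curves are unchanged. At $q$ they have a rational ramification point. At all other places they have a model with geometrically integral special fibre, and so an $\ell'$-point. Thus $B'$ is soluble.

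By Lemma \ref{lem:local}, the local conditions for $B$ and $B'$ agree away from $q$. Let $\kappa\in S_h(B')$. By global reciprocity, its localisation at $q$ is orthogonal to that of $S_h^*(B)$. Under the hypothesis of (ii) it is therefore unramified, and so it is zero by Lemma \ref{lem:local}. This gives one inclusion in (ii), and the other is clear. The proof of (iii) is the same.
\end{proof}

\section{Descent: Finalisation}

We now prove Proposition \ref{prop:descent}.

\begin{lemma}\label{lem:minimal}
After replacing $k$ by an $\ell'$-extension, there is a soluble $B$ such that, for $h=f$ and $h=g$, we have $S_h(B)=\FF_\ell c_h$ and, if $\ell$ is odd, $S_h^*(B)=0$.
\end{lemma}

\begin{proof}
We first arrange that
\begin{equation}\label{eq:equal}
\dim S_h(B)=\dim S_h^*(B)\qquad(h=f,g)
\end{equation}
holds for $B=1$. For $\ell=2$ there is nothing to do. For odd $\ell$, replace $k$ by a quadratic extension, linearly disjoint from $E$, in which $\zeta\in k_v$ at every place that is not good. The pair $f,g$ remains admissible. Neither $\Lambda$ nor $\Lambda^*$ has global invariants, so the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} gives
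\[\frac{\#S_h(1)}{\#S_h^*(1)}=\prod_v\frac{\#L_v(1)}{\#H^0(k_v,\Lambda)}.\]
The factors at good places equal $1$. Any other factor is the ratio of the orders of the cokernel and kernel of $1-\zeta$ on $J(k_v)$. Its $(\ell-1)$-th power is the same ratio for multiplication by $\ell$, namely $|\ell|_v^{-\dim J}$. So \eqref{eq:equal} follows from the product formula.

Suppose that $B$ is soluble, satisfies \eqref{eq:equal}, and has $\dim S_f(B)\geq2$. Choose a movable class in $S_f(B)$ and, if $\ell$ is odd, a non-zero class in $S_f^*(B)$. Let $\sigma$ fix $\zeta$, and have cycle type $(1,1,N-2)$ on the roots of $f$ and $(1,N'-1)$ on those of $g$. By \eqref{eq:perm}, the invariants of $\sigma$ have dimension $1$ in $\Lambda_f$ and $\Lambda_f^*$, and dimension $0$ in $\Lambda_g$ and $\Lambda_g^*$.

Apply Lemma \ref{lem:prime}. The unramified cohomology groups at $q$ have these same dimensions, so all four localisation maps are surjective. Hence, on passing to $B'$, the dimensions of $S_f$ and $S_f^*$ drop by one, while $S_g$ and $S_g^*$ are unchanged. We repeat this step, and then exchange the roles of $f$ and $g$, until all four groups have dimension $1$. This finishes the proof for $\ell=2$.

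For odd $\ell$ we apply Lemma \ref{lem:prime} once more, to generators of $S_f^*(B)$ and $S_g^*(B)$. This time we take $\sigma(\zeta)=\zeta^{-1}$, with cycle types $(1,N-1)$ and $(1,N'-1)$. As $N-1$ and $N'-1$ are even, \eqref{eq:perm} shows that $\Lambda_h^\sigma=0$ and $\dim(\Lambda_h^*)^\sigma=1$. Again all four localisation maps are surjective. So $S_h(B')=S_h(B)$ and $S_h^*(B')=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
Take $B$ from Lemma \ref{lem:minimal}, let $C$ be $C_{Bf}$ or $C_{Bg}$, and let $J$ be its Jacobian. For an abelian variety $A$, write $\Sha(A)$ for the $\ell$-primary part of its Tate--Shafarevich group. By Hypothesis (F), $\Sha(J)$ is finite, and hence so is $\Sha(A)$ for every $A$ isogenous to $J$. The kernel of
\begin{equation}\label{eq:sha}
\psi:\Sha(J)\to\Sha(J/\Lambda)
\end{equation}
is the image of $S_h(B)$. So it is generated by the class of $\Pic^1(C)$, and has order $1$ or $\ell$. We claim that it is trivial.

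Suppose that $\ell$ is odd. Since $S_h^*(B)=0$, the dual isogeny is injective on Tate--Shafarevich groups. By Cassels--Tate duality \cite[Chapter I, Section 6]{Mi}, the map \eqref{eq:sha} is then surjective. The endomorphism $\zeta-\zeta^{-1}$ identifies $J/\Lambda$ with the quadratic twist of $J$ by $k(\zeta)/k$. Thus both varieties are principally polarised, and both groups in \eqref{eq:sha} have square order. So the kernel cannot have order $\ell$.

Suppose that $\ell=2$. Then $\psi$ is multiplication by $2$, so $\Sha(J)$ is cyclic. It carries a perfect antisymmetric pairing, and hence has order at most $2$. The curve $C$ has divisors of every degree over every completion, so by Poonen and Stoll \cite[Theorem 8 and Corollary 12]{PS} this order is a square. The claim follows.

Thus $C$ has a Galois invariant divisor class of degree one. The obstruction to representing it by a divisor over $k$ lies in the Brauer group of $k$. It vanishes over each completion, because $C$ has a divisor of degree one there. Hence it vanishes, and $C$ has a divisor of degree one over $k$.
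\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\end{document}
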